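\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{High-Dimensional Change-Point Estimation:\\ Turning Any Test into an Estimator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Detecting a high-dimensional signal in Gaussian noise often appears to be computationally easier than estimating it. We show that this gap disappears, for every class of signals, once false alarms are required to be exponentially rare. Let a test with false-alarm probability $\alpha$ be given as a black box, and let $\mu$ be any unknown signal that it detects with constant probability. From one observation at $1+\epsilon$ times the signal-to-noise ratio, our algorithm finds a unit vector whose inner product with $\mu$ is at least $(1-\epsilon)\sqrt{2\log(1/\alpha)}-O_\epsilon(1)$. It calls the test a number of times polynomial in the dimension and in $\log(1/\alpha)$. Both leading constants are optimal, even among estimators of unlimited running time. Consequently, weak recovery and exponentially reliable detection have exactly the same polynomial-time threshold, for every prior on a sphere. For change-point problems, it follows that a filtered derivative applied to a learned projection matches any efficient detector up to a constant factor in delay, and that it localizes the changes as well. Finally, we show that any algorithm certifying a bound on the Gaussian supremum over an atomic set yields a convex relaxation of that width, up to a logarithm.
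\end{abstract}

\textbf{Keywords}: Search-to-decision reductions; computational thresholds; filtered derivative; Gaussian width.

\section{Introduction}

A procedure that monitors high-dimensional data is usually asked three questions: whether the mean has changed, when it changed, and what the change was. Successful methods answer the first two by way of the third. Soh and Chandrasekaran \cite{SC}, for example, average the data over a window, denoise the average by convex optimization, and compare neighboring windows. Their method succeeds when
\begin{equation}\label{eq:SC}
\Delta_{\min}^2T_{\min}\gtrsim\sigma^2\{\eta^2+\log n\}.
\end{equation}
Here $\Delta_{\min}$ is the smallest change, $T_{\min}$ the shortest stationary stretch, $\sigma$ the noise level, $n$ the length of the sequence, and $\eta$ a Gaussian width that measures the quality of the denoiser. Following \cite{CJ}, they trade data for running time by weakening the convex relaxation. They close by asking for efficient methods of quickest change detection that exploit structure.

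Behind this program lies a basic question: \emph{is anything lost by detecting through estimation?} Without limits on computation, the relation between mutual information and mean squared error \cite{GSV} ties the two tasks together. That relation concerns the likelihood ratio and the posterior mean, which are intractable in many of the problems of interest. For efficient algorithms there is good evidence that detection can be much easier than recovery \cite{BJ,SW}. A fast detector with very few false alarms might therefore exist at noise levels where no fast denoiser does anything useful. We prove that this cannot happen.

\subsection{Our contributions}

Suppose that a test fires with probability at most $\alpha$ on $\cN(0,I_p)$ and with constant probability on $\cN(\mu,I_p)$. Our main result, Theorem~\ref{thm:main}, converts it into an estimator. The estimator receives one draw from $\cN(\sqrt{1+\epsilon}\,\mu,I_p)$ and returns a unit vector $u$ with
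\begin{equation}\label{eq:informal}
\ip{u}{\mu}\ \ge\ (1-\epsilon)\sqrt{2\log(1/\alpha)}-O_\epsilon(1).
\end{equation}
We assume nothing about the signal: no sparsity, symmetry, convexity or prior distribution. We also assume nothing about the workings of the test. The overhead is polynomial in $p$ and $\log(1/\alpha)$, so the result applies when $\alpha$ is far too small to be observed by simulation.

We draw the following consequences from this result and its proof.
\begin{enumerate}
\item \emph{Equality of thresholds.} For any prior on a sphere, let $\mathcal E(s)$ be the best false-alarm exponent, and $\mathcal Q(s)$ the best squared correlation with the signal, attainable in polynomial time at signal-to-noise ratio $s$. Then
\[
\tfrac12\textstyle\int_0^s\mathcal Q(r)\,dr\ \le\ \mathcal E(s)\ \le\ \tfrac s2\,\mathcal Q(s+).
\]
In particular the two functions become positive at the same point (Corollary~\ref{cor:threshold}).
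\item \emph{Universality of the filtered derivative.} Any test that compares two windows of length $w$ at level $\alpha\le1/n$ yields an online algorithm that locates all changes to within $O(w\log n/\log(1/\alpha))$, provided that $T_{\min}\gtrsim w$ (Theorem~\ref{thm:cp}). Any quickest change detector is matched, up to a universal factor in delay, by one that estimates a direction and thresholds a scalar average (Corollary~\ref{cor:qcd}).
\item \emph{Universality of convex relaxation.} Any algorithm that certifies the bound $t$ on the Gaussian supremum over an atomic set yields a cutting-plane denoiser whose output lies in a convex relaxation of width $O(t\log p)$ (Theorem~\ref{thm:convex}).
\end{enumerate}
All of these reductions are unconditional and have polynomial overhead. The polynomials are large, so the results describe what efficient algorithms can do and are not proposed for practical use.

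\subsection{Related work}

The closest work proves the opposite implication. Ding, Hua, Slot and Steurer \cite{DHSS} turn weak recovery into a test with a very small false-alarm probability by cross-validation. Li \cite{Li} develops this into a general method for conditional lower bounds, and suggests that the absence of exponentially strong testing may be the main cause of detection--recovery gaps. Corollary~\ref{cor:threshold} supplies the converse for additive Gaussian models, so that this reduction loses nothing at the level of thresholds. Nagda and Wein \cite{NW} amplify weak tests to strong tests, also at a $1+\epsilon$ cost in signal strength, in Gaussian models that satisfy two structural conditions. Their reduction produces a test and does not address estimation.

Known reductions from search to decision use the structure of a particular problem, as for planted clique \cite{AAK}, or use Yao's hybrid argument \cite{Yao}, as in the passage from refutation to learning \cite{KL,Vad}. In our setting the hybrid argument uses only the difference between power and level, and guarantees an inner product of order one in \eqref{eq:informal} however small $\alpha$ is. We know of no earlier general reduction that preserves the signal-to-noise ratio even up to a constant factor.

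Since \cite{SC}, optimal or nearly optimal change-point procedures have been found for particular structures, notably sparsity \cite{CWS,LGS,PCV}. Projection onto a well-chosen direction is studied in \cite{AK,WS}. Our results show that this device is without loss of generality for every structure and every polynomial computational budget.

Several ingredients of our proofs are borrowed. Steering a Brownian path along the gradient of a conditional expectation is familiar from stochastic proofs of Gaussian inequalities \cite{Bor00}. Monte Carlo steering into a set of large measure appears in computational concentration of measure \cite{EMM}. Splitting Gaussian observations is standard in average-case reductions \cite{BBH}, and repetition on highly correlated copies is used in \cite{NW}. The combination of H\"older's inequality and hypercontractivity in Proposition~\ref{prop:drift} is in the spirit of R\'enyi analyses of Langevin dynamics \cite{AC,VW}. The algorithm of Theorem~\ref{thm:convex} follows the round-or-cut pattern of \cite{CFLP}.

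\subsection{Paper outline}

Section~\ref{sec:background} fixes the model and collects the tools. Section~\ref{sec:main} presents the reduction and proves the main theorem from three propositions. Section~\ref{sec:tradeoffs} treats localization, detection delay and convex relaxation, and Section~\ref{sec:conclusions} lists open questions. The remaining proofs are in the Appendix.

\section{Background on Tests and Gaussian Observations}\label{sec:background}

Throughout, $\|\cdot\|$ is the Euclidean norm, $g,g',g_1,g_2,\dots$ are independent standard Gaussian vectors, and $C$ denotes a universal constant that may vary. The \emph{direction} of a vector $v$ is $v/\|v\|$, or a fixed unit vector if $v=0$.

\subsection{Tests as black boxes}

A \emph{test} is a measurable, possibly randomized map into $\{0,1\}$. It \emph{fires} when it outputs $1$. Our algorithms access a test only by calling it, with fresh internal randomness in each call. The \emph{cost} of an algorithm is the number of calls, real arithmetic operations and Gaussian draws that it uses.

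\subsection{Splitting and merging observations}\label{sec:split}

A \emph{sample of $\mu$ of amplitude $a$} is a draw from $\cN(a\mu,I)$. A pair $(y,x)$ has amplitude $e=(s,c)\in\R^2$ if $y$ and $x$ are independent samples of amplitudes $s$ and $c$. For $d\in\R^2$ and $B\in\R^p$ we write $d\otimes B=(d_1B,d_2B)$. Given an orthonormal basis $d',d$ of $\R^2$, every pair can be written uniquely as
\begin{equation}\label{eq:rotate}
(y,x)=d'\otimes A+d\otimes B .
\end{equation}
The pair has amplitude $e$ exactly when $A$ and $B$ are independent samples of amplitudes $\ip{d'}{e}$ and $\ip{d}{e}$. Fresh noise has amplitude zero. Hence, without knowing $\mu$, we can split or merge samples in any way that does not increase the sum of the squared amplitudes. In particular, if $B\sim\cN(\mu,I)$ and $\bar g=N^{-1}\sum_{i\le N}g_i$, then
\begin{equation}\label{eq:increments}
B_i=B/N+(g_i-\bar g)/\sqrt N,\qquad i=1,\dots,N,
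\end{equation}
are independent $\cN(\mu/N,I/N)$ vectors with sum $B$.

\subsection{Smoothing inequalities and Gaussian width}

For $\rho\in(0,1)$ let $T_\rho f(y)=\E f(\rho y+\sqrt{1-\rho^2}\,g)$, and write $\|f\|_a=(\E|f(g)|^a)^{1/a}$. For nonnegative $f,f'$ we use Nelson's hypercontractive inequality \cite{Nel} and Borell's reverse inequality \cite{Bor82}, the latter in its two-function form \cite{MORSS}:
\begin{align}
\|T_\rho f\|_a&\le\|f\|_{1+\rho^2(a-1)}\qquad(a\ge1),\label{eq:nelson}\\
\E[f'(g)\,T_\rho f(g)]&\ge\|f\|_{1-\rho}\,\|f'\|_{1-\rho}.\label{eq:borell}
\end{align}
The Gaussian width of a bounded set $\mathcal C\subset\R^p$ is $\omega(\mathcal C)=\E\sup_{x\in\mathcal C}\ip{g}{x}$.

\section{From Tests to Estimators}\label{sec:main}

We allow the test a second input $W\sim\cN(\nu,I_q)$ whose unknown mean is the same under both hypotheses. It will later carry the signal that precedes a change. On a first reading one may take $q=0$.

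\subsection{Motivation}

The natural first attempt is to move the mean from $\mu$ to $0$ and to estimate the gradient of the firing probability where it drops. This reveals only the first reason for which the test stops firing. For instance, a test may require, among other things, that $\|y\|^2$ be close to $p+\|\mu\|^2$. It can then fall silent early on the segment, at a boundary whose normal is almost orthogonal to $\mu$. Beyond that point, polynomially many calls along the segment return only zeros.

We argue instead by forgery. Suppose that no efficiently computable unit vector has inner product above $\kappa$ with $\mu$. Then a sample of amplitude $r$ can be disguised as pure noise, in the eyes of any one efficient observer, by a push of length $r\kappa$. Repeating this step, we turn pure noise into a vector on which the test fires as often as on a true sample. We also show that the forged vector is no more distinguishable from noise than a Gaussian shifted by about $\kappa$. A test of level $\alpha$ cannot fire on such a vector unless $\kappa$ is about $\sqrt{2\log(1/\alpha)}$ or more.

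Two devices make the constants sharp. First, each step moves the amplitude of a pair of samples at a right angle to itself, so that the data it consumes are of second order in the step length. Second, after each step we refresh a small part of the forged vector with new noise and store the part removed. This makes the forged vector an Ornstein--Uhlenbeck chain with bounded drift, while no data are discarded.

\subsection{Our approach to estimation from a test}

\paragraph{Steering.} The basic subroutine takes a test $F$ on $\R^p$, a vector $B\in\R^p$, a budget $b\ge0$, a radius $R>0$ and an accuracy $\xi>0$. Let $N=\lceil4R^4/\xi^2\rceil$ and $M=\lceil16R^2p/\xi^2\rceil$. Split $B$ as in \eqref{eq:increments} and set $Z_0=0$. For $i=1,\dots,N$, put $t_i=(N-i+1)/N$ and, with fresh Gaussian vectors, compute
\[
\frac1{M\sqrt{t_i}}\sum_{l=1}^MF(Z_{i-1}+\sqrt{t_i}\,g_l)\,g_l .
\]
Let $\hat D_i$ be the projection of this vector onto the centered ball of radius $1/(2\sqrt{t_i})$, let $n_i$ be the direction of $\hat D_i$, and set $Z_i=Z_{i-1}+B_i+bn_i/N$. The subroutine returns
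\[
B'=Z_N\qquad\text{and}\qquad V=-\frac1N\sum_{i=1}^N\hat D_i .
\]

\paragraph{The schedule.} Fix $\epsilon\in(0,1/2]$. For an integer $m\geq 1$ define
\[
\rho=\epsilon^{1/m},\qquad h=\frac{1-\rho}{\rho(1-\epsilon)},\qquad s_j=\frac{1-\rho^j}{1-\epsilon},\qquad\tilde s_j=s_j+h=\frac{s_{j+1}}\rho .
\]
Thus $s_0=0$ and $s_m=1$.

\begin{lemma}\label{lem:schedule}
There are $m=m(\epsilon)$ and positive numbers $c_j,\tilde c_j$ such that the vectors $e_j=(s_j,c_j)$ and $\tilde e_j=(\tilde s_j,\tilde c_j)$ satisfy, for $0\le j<m$,
\[
e_j-\tilde e_j\perp\tilde e_j,\qquad\|e_{j+1}\|=\|\tilde e_j\|,\qquad\|e_j\|^2\le1+\epsilon/2,\qquad0<r_j:=\|e_j-\tilde e_j\|\le1 .
\]
\end{lemma}

The \emph{refresh} $\mathcal R_j$ draws a new $g$ and maps $(y,x)$ to $(y',x')$, where
\[
y'=\rho y+\sqrt{1-\rho^2}\,g,\qquad x'=\frac{\tilde c_j\,x+\sqrt{1-\rho^2}\,\tilde s_j\,\bigl(\sqrt{1-\rho^2}\,y-\rho g\bigr)}{c_{j+1}} .
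\]
The lemma gives $c_{j+1}^2=\tilde c_j^2+(1-\rho^2)\tilde s_j^2$. Hence $\mathcal R_j$ maps a pair of amplitude $\tilde e_j$ to a pair of amplitude $e_{j+1}$.

\paragraph{A chain of tests.} Let $\phi$ be the given test, with level $\alpha$ and power $\beta$. Put
\[
z=\sqrt{2\log(1/\alpha)},\quad K=z-\sqrt{2\log(2/\beta)},\quad\kappa=(1-\epsilon)K,\quad\Lambda=\kappa+1+4\sqrt p .
\]
Assume that $K>0$; the other case is trivial and is treated in the proof. Let $\phi_m(y,x,W)=\phi(y,W)$. For $j=m-1,\dots,0$, define $\phi_j(y,x,W)$ as follows. Decompose $(y,x)$ as in \eqref{eq:rotate}, using $d'=\tilde e_j/\|\tilde e_j\|$ and $d=(e_j-\tilde e_j)/r_j$. With $A$ and $W$ held fixed, consider the test
\[
F_j(v)=\phi_{j+1}\bigl(\mathcal R_j(d'\otimes A+d\otimes v),\,W\bigr).
\]
Steer $B$ against $F_j$ with budget $r_j\kappa$, radius $2\Lambda$ and accuracy $\beta/(4m)$, obtaining $B'$ and a vector $V_j$. The output of $\phi_j$ is that of a fresh call $F_j(B')$.

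\paragraph{The estimator.} Let $\varrho^2=(1+\epsilon/2)/(1+3\epsilon/4)$ with $\varrho>0$. Let $I$ be the number in Proposition~\ref{prop:select} below, for $c=\beta/(4m+4)$.
\begin{enumerate}
\item \textbf{[Input]:} The test $\phi$, the parameters $\alpha,\beta,\zeta,\epsilon$, and a sample of $(\mu,\nu)$ of amplitude $\sqrt{1+\epsilon}$.
\item \textbf{[Splitting]:} Split it into a sample $U_0$ of $(\mu,\nu)$ of amplitude $\sqrt{1+3\epsilon/4}$ and a sample $Y_{\rm val}$ of $\mu$ of amplitude $\sqrt\epsilon/2$.
\item \textbf{[Copying]:} For $i=1,\dots,I$, set $U_i=\varrho U_0+\sqrt{1-\varrho^2}\,g_i$, which has amplitude $\sqrt{1+\epsilon/2}$.
\item \textbf{[Candidates]:} For each $i$, draw $j$ uniformly from $\{0,\dots,m\}$. If $j<m$, convert $U_i$ into a pair of samples of $\mu$ of amplitude $e_j$ and a sample $W$ of $\nu$ of amplitude $1$, run $\phi_j$, and let $v_i$ be the direction of $V_j$. If $j=m$, let $v_i$ be the direction of the $\R^p$ component of $U_i$.
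\item \textbf{[Output]:} The candidate $u=v_i$ that maximizes $\ip{v_i}{Y_{\rm val}}-\sqrt{2\log(8i^2/\zeta)}$.
\end{enumerate}

\begin{theorem}\label{thm:main}
For each $\epsilon\in(0,1/2]$ there is a constant $C_\epsilon$ with the following property. Let $\alpha,\beta,\zeta\in(0,1)$, let $\phi$ be any test on $\R^p\times\R^q$, and let $(\mu,\nu)$ be any point such that
\[
\prob\{\phi(g,\nu+g')=1\}\le\alpha\qquad\text{and}\qquad\prob\{\phi(\mu+g,\nu+g')=1\}\ge\beta .
\]
Given one draw from $\cN(\sqrt{1+\epsilon}\,(\mu,\nu),I_{p+q})$, the estimator returns a unit vector $u$ that satisfies
\begin{equation}\label{eq:main}
\ip{u}{\mu}\ \ge\ (1-\epsilon)\sqrt{2\log\frac1\alpha}-C_\epsilon\sqrt{\log\frac2{\beta\zeta}}
\end{equation}
with probability at least $1-\zeta$. Its cost is at most $\{2(p+q+\log(1/\alpha))/(\beta\zeta)\}^{C_\epsilon}$.
\end{theorem}

\paragraph{Remark.} The estimator does not depend on $(\mu,\nu)$, so it works for all signals that the test detects. Neither leading constant can be improved, whatever the running time. The likelihood ratio test for a known $\mu$ has power $1/2$ at level $e^{-\|\mu\|^2/2}$, while $\ip u\mu\le\|\mu\|$; so $\sqrt2$ is optimal. The signal-to-noise ratio $1+\epsilon$ cannot be replaced by any constant below $1$, even if the main term of \eqref{eq:main} is reduced by a constant factor (Appendix~\ref{app:three}).

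\subsection{Proof of Theorem \ref{thm:main}}

The proof rests on three propositions, which are proved in the Appendix. The first says that steering either hides the signal or finds it.

\begin{proposition}\label{prop:steer}
The steering subroutine always satisfies $\|B'-B\|\le b$ and $\|V\|\le1$. If $B\sim\cN(\mu,I)$ and $\|\mu\|+b\le R$, then
\[
\E\bigl[\ip V\mu-b\|V\|\bigr]\ \ge\ \E F(g)-\E F(B')-\xi .
\]
\end{proposition}

The second says that an adaptive drift of size $K$ obeys the same bound that H\"older's inequality gives for a fixed shift of size $K$.

\begin{proposition}\label{prop:drift}
Let $y_0\sim\cN(0,I)$ and $y_j=\rho y_{j-1}+(1-\rho)k_j+\sqrt{1-\rho^2}\,g_j$ for $1\le j\le m$. Suppose that $\|k_j\|\le K$ and that $g_j$ is independent of $(y_{j-1},k_j)$. Then, for all measurable $f:\R^p\to[0,1]$ and all $\tau>0$,
\[
\E f(y_m)\le e^{K^2/(2\tau)}\,\bigl(\E f(g)\bigr)^{1/(1+\tau)} .
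\]
\end{proposition}

The third turns an occasional success into a reliable one.

\begin{proposition}\label{prop:select}
Suppose that each candidate satisfies $\E\min\{(\ip{v_i}\mu-\kappa)_+,\Lambda\}\ge c$, where $0<c\le1$. Let $D=1/(1-\varrho)$ and $I=\lceil(8(\Lambda+1)^2/(c\zeta))^{D+1}\rceil$. Then, with probability at least $1-\zeta$, the output satisfies $\ip u\mu\ge\kappa-C_\epsilon\sqrt{\log(2/(c\zeta))}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $K\le0$, return the first coordinate vector multiplied by the sign of the first observed coordinate. Then $\ip u\mu$ is at least minus the absolute value of the noise in that coordinate. It is therefore at least $-\sqrt{2\log(2/\zeta)}$ with probability $1-\zeta$, which gives \eqref{eq:main} when $C_\epsilon\ge3$. From now on let $K>0$.

Let $\beta_j$ be the probability that $\phi_j$ fires when $(y,x)$ has amplitude $e_j$ and $W\sim\cN(\nu,I)$ is independent of it. Since $s_m=1$, we have $\beta_m\ge\beta$.

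\emph{The first test rarely fires.} Run $\phi_0$ and follow its final call at each level, ignoring the auxiliary calls made while steering. This gives inputs $(y_j,x_j)$ to $\phi_j$ for $j=0,\dots,m$, and the output is $\phi(y_m,W)$. As $s_0=0$, the vector $y_0$ is standard Gaussian and independent of $W$. At level $j$, steering changes the pair by $d\otimes(B'-B)$. Since $|d_1|=h/r_j$ and $\|B'-B\|\le r_j\kappa$, it moves $y_j$ by at most $h\kappa$. The refresh then multiplies by $\rho$ and adds new noise. Because $\rho h\kappa=(1-\rho)K$, Proposition~\ref{prop:drift} applies conditionally on $W$. Averaging over $W$ with Jensen's inequality, and choosing $\tau=K/(z-K)$, we obtain
\[
\beta_0\le\exp\Bigl\{\frac{K^2}{2\tau}-\frac{z^2}{2(1+\tau)}\Bigr\}=e^{-(z-K)^2/2}=\beta/2 .
\]

\emph{Comparing consecutive tests.} Let $(y,x)$ have amplitude $e_j$. By the orthogonality in Lemma~\ref{lem:schedule}, $A$ and $B$ are independent samples of amplitudes $\|\tilde e_j\|$ and $r_j$. If $B$ is replaced by pure noise, the pair $d'\otimes A+d\otimes g$ has amplitude $\tilde e_j$, and its refresh has amplitude $e_{j+1}$. Thus $\E F_j(g)=\beta_{j+1}$, whereas $\E F_j(B')=\beta_j$ by definition.

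Suppose that $\|\mu\|\le\Lambda$, so that $\|r_j\mu\|+r_j\kappa\le2\Lambda$. Proposition~\ref{prop:steer}, applied conditionally on $(A,W)$, gives
\[
r_j\,\E\bigl[\ip{V_j}\mu-\kappa\|V_j\|\bigr]\ge\beta_{j+1}-\beta_j-\frac\beta{4m}.
\]
Let $\bar V_j$ be the direction of $V_j$. Since $r_j\|V_j\|\le1$, the left side is at most $\E(\ip{\bar V_j}\mu-\kappa)_+$. Summing over $j$ yields
\[
\sum_{j=0}^{m-1}\E(\ip{\bar V_j}\mu-\kappa)_+\ \ge\ \beta_m-\beta_0-\beta/4\ \ge\ \beta/4 .
\]
These inner products are at most $\Lambda$. So the hypothesis of Proposition~\ref{prop:select} holds with $c=\beta/(4m+4)$.

If instead $\|\mu\|>\Lambda$, we use the choice $j=m$. For $a\ge1$, the direction $v$ of $a\mu+g$ satisfies $a\ip v\mu\ge\|a\mu+g\|-\|g\|\ge a\|\mu\|-2\|g\|$. With probability at least $3/4$ we have $\|g\|\le2\sqrt p$, and then $\ip v\mu\ge\kappa+1$. So the same hypothesis holds.

Proposition~\ref{prop:select} and the definition of $\kappa$ now give \eqref{eq:main}. Each $\phi_j$ calls $\phi_{j+1}$ exactly $NM+1$ times. The numbers $N$, $M$ and $I$ are polynomial in $p$, $\log(1/\alpha)$, $1/\beta$ and $1/\zeta$, and the depth $m$ depends only on $\epsilon$. This proves the bound on the cost.
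\end{proof}

\subsection{Signal reconstruction}

If the right side $\kappa'$ of \eqref{eq:main} is positive, then $\hat\mu=\kappa'u$ satisfies $\|\hat\mu-\mu\|^2\le\|\mu\|^2-\kappa'^2$ whenever \eqref{eq:main} holds. A test of level $\alpha$ thus yields a denoiser that recovers almost $2\log(1/\alpha)$ of the energy of the signal.

To state the asymptotic form, let $N_p\to\infty$ be known integers bounded by a polynomial in $p$. Let $\mu$ be drawn from an arbitrary prior on the sphere of radius $\sqrt{N_p}$ in $\R^p$, and observe $Y=\sqrt s\,\mu+g$. For $s>0$ define the following two quantities, with limits taken as $p\to\infty$.
\begin{itemize}
\item $\mathcal E(s)$ is the supremum of all $a\ge0$ for which a polynomial-time test fires on $Y$ with probability tending to one, and on $g$ with probability at most $e^{-aN_p}$ for large $p$.
\item $\mathcal Q(s)$ is the supremum of all $a\ge0$ for which a polynomial-time algorithm, given $Y$, returns $u$ with $\|u\|\le1$ and $\prob\{\ip u\mu\ge\sqrt{aN_p}\}\to1$.
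\end{itemize}
Efficient weak recovery means that $\mathcal Q(s)>0$. The function $\mathcal Q$ is nondecreasing, because an algorithm can add noise. We write $\mathcal Q(s+)$ for its right limit.

\begin{corollary}\label{cor:threshold}
For every such sequence of priors and every $s>0$,
\[
\frac12\int_0^s\mathcal Q(r)\,dr\ \le\ \mathcal E(s)\ \le\ \frac s2\,\mathcal Q(s+).
\]
In particular, $\inf\{s:\mathcal E(s)>0\}=\inf\{s:\mathcal Q(s)>0\}$.
\end{corollary}

The lower bound is a sequential version of the cross-validation argument of \cite{DHSS,Li}. The upper bound is the new part. It shows that hardness of weak recovery below a threshold, in any of these models, rules out exponentially reliable detection below the same threshold. At the other extreme, an efficient test with the Neyman--Pearson exponent $s/2$ gives correlation arbitrarily close to one at every larger signal-to-noise ratio.

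\section{Tradeoffs for Arbitrary Change-Point Detectors}\label{sec:tradeoffs}

We return to independent observations $Y[t]\sim\cN(X^\star[t],\sigma^2I_p)$ with known $\sigma$ and a piecewise constant mean. The change-points form the set $\tau^\star=\{t:X^\star[t]\ne X^\star[t+1]\}$. We let $T_{\min}$ be the length of the shortest constant segment, the first and last included.

\subsection{False alarm and localization tradeoffs}

A \emph{two-window test} of length $w$ takes $2w$ observations. It \emph{separates $(x,x')$ at level $\alpha$} if it fires with probability at most $\alpha$ when all observations have mean $x$, and with probability at least $1/2$ when the last $w$ have mean $x'$ instead. Such a test may exploit structure in the two signals and not only in their difference.

\begin{lemma}\label{lem:direction}
There is a universal integer $C_1$ with the following property. Suppose that a two-window test of length $w$ separates $(x,x')$ at level $\alpha\le1/16$, and let $\alpha^3\le\zeta\le1/4$. From $C_1w$ observations of each of $x$ and $x'$ one can compute a unit vector $u$ such that, with probability at least $1-\zeta$,
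\[
\ip u{x'-x}\ \ge\ G:=\frac\sigma8\sqrt{\frac{\log(1/\alpha)}w}.
\]
The cost is polynomial in $p$, $w$, $\log(1/\alpha)$ and $1/\zeta$.
\end{lemma}

Let $n\ge16$ and $\alpha\le1/n$. Put $L=\max\{C_1,4096\}\,w$ and $\ell=\lceil64\sigma^2\log n/G^2\rceil$, so that $\ell\le L$. Divide time into consecutive blocks $J_1,J_2,\dots$ of length $L$. For each $i\ge3$ with $(i+2)L\le n$, do the following.
\begin{enumerate}
\item \textbf{[Estimation]:} Apply Lemma~\ref{lem:direction} with $\zeta=n^{-3}$ to the blocks $J_{i-2}$ and $J_{i+2}$, obtaining $u_i$.
\item \textbf{[Filtered derivative]:} For $t\in J_i$, compute $S[t]=\ell^{-1}\sum_{k=1}^\ell\ip{u_i}{Y[t+k]-Y[t+1-k]}$.
\item \textbf{[Output]:} In increasing order, report each $t$ with $S[t]\ge G/2$, unless it lies within $2\ell$ of the previous report.
\end{enumerate}

\begin{theorem}\label{thm:cp}
Suppose that the test separates $(X^\star[t],X^\star[t+1])$ at level $\alpha$ for every $t\in\tau^\star$, and that $T_{\min}\ge4L$. With probability at least $1-1/n$, the algorithm makes exactly one report $\hat t$ for each $t\in\tau^\star$ and no others, and
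\[
|\hat t-t|\le4096\,\frac{w\log n}{\log(1/\alpha)} .
\]
Its cost is polynomial in $n$, $p$ and $\log(1/\alpha)$.
\end{theorem}

As an illustration, consider the test of \cite{SC}, which compares two denoised averages. Under \eqref{eq:SC} and with $w\asymp T_{\min}$, their concentration bounds give $\log(1/\alpha)\gtrsim\Delta_{\min}^2w/\sigma^2$. The error in Theorem~\ref{thm:cp} is then $O(\sigma^2\log n/\Delta_{\min}^2)$, with no dependence on $\eta$, in place of their $O(\sigma(\eta+\sqrt{\log n})\sqrt w/\Delta_{\min})$. For that test one could also project directly onto the denoised difference. The point of the theorem is that the test need not contain any estimator.

Apart from the factor $\log n$, the exchange between false alarms and accuracy can be reversed.

\begin{proposition}\label{prop:converse}
There is a universal $\alpha_0>0$ with the following property. Let $1\le\ell\le T$ be integers, and consider $3T$ observations with a single change from $x$ to $x'$, either at $T$ or at $T+\ell$. Suppose that an estimator of the change-point has error less than $\ell/2$ with probability at least $1-\alpha_0$ in both cases. Then a two-window test of length $CT$, of cost polynomial in $p$ and $T$, separates $(x,x')$ at level $e^{-T/\ell}$. This test calls the estimator and does not otherwise depend on $(x,x')$.
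\end{proposition}

\subsection{Run length and delay tradeoffs}

In quickest detection, the mean moves at an unknown time from $0$ to an unknown element of a set $\mathcal D\subseteq\R^p$. A \emph{detector} is a randomized algorithm that updates a state after each observation and may raise an alarm. Its \emph{run length} is the expected time to an alarm when there is no change. Following Lorden \cite{Lor}, we say that it has \emph{delay} at most $d$ if, from every state it can reach before an alarm and for every $\delta\in\mathcal D$, it stops after at most $d$ further observations of mean $\delta$ in expectation.

A \emph{projection detector} has a special form. It computes a unit vector from each block of observations, and it stops when the inner product of that vector with the average of the next block exceeds a fixed threshold.

\begin{corollary}\label{cor:qcd}
Let $\mathcal D$ be arbitrary, and suppose that some detector has run length at least $A\ge2$ and delay at most $d$. Then some projection detector has run length at least $A$ and delay at most $Cd$. It stores one fixed state of the original detector. Its cost per observation, counting each update of the original detector as a call, is polynomial in $p$, $d$ and $\log A$.
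\end{corollary}

The design problem raised at the end of \cite{SC} therefore reduces, for every structure and up to a universal constant, to the design of an efficient estimator.

\subsection{Running time and convex relaxation tradeoffs}

Let $\mathcal A$ be a set of atoms in the unit ball $\mathbb B$ of $\R^p$. The time--data tradeoffs of \cite{CJ,SC} come from tractable convex sets that contain $\mathcal A$ and have small Gaussian width. Optimizing over such a set proves, for most $g$, an upper bound on $\sup_{a\in\mathcal A}\ip ag$. Following \cite{BKW}, we consider arbitrary algorithms with this ability. A test $F$ is a \emph{certifier at level $t$} if
\[
F(v)=1\ \text{ only when }\ \sup_{a\in\mathcal A}\ip av\le t,\qquad\text{and}\qquad\prob\{F(g)=1\}\ge1/2 .
\]
The set on which a certifier fires need not be convex or regular in any way. Nevertheless, a convex relaxation can always be extracted from it.

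\begin{theorem}\label{thm:convex}
Let $F$ be a certifier for $\mathcal A$ at level $t\ge1$. There is a convex set $\mathcal C\supseteq\mathcal A$ with $\omega(\mathcal C)\le Ct\log(2p)$, and an algorithm with the following property. Given any $y\in\R^p$ and $\zeta\in(0,1)$, it constructs a polyhedron $\mathcal P\supseteq\mathcal A$ such that the projection $\hat x$ of $y$ onto $\mathcal P\cap\mathbb B$ lies in $\mathcal C$ with probability at least $1-\zeta$. Its cost, and the number and size of the convex quadratic programs that it solves, are polynomial in $p$, $t$, $\|y\|$ and $\log(1/\zeta)$.

On that event, for every decomposition $y=x^\star+\varepsilon$ with $x^\star\in\operatorname{conv}(\mathcal A)$,
\begin{equation}\label{eq:basic}
\|\hat x-x^\star\|^2\le\sup_{x\in\mathcal C}\ip\varepsilon{x-x^\star}.
\end{equation}
\end{theorem}

For an average of $w$ Gaussian observations, the right side of \eqref{eq:basic} has mean $\sigma\omega(\mathcal C)/\sqrt w$. This is the usual global-width guarantee for projection onto $\mathcal C$. The inequality holds for arbitrary noise, although $F$ is only assumed to work on Gaussian inputs. We do not obtain a membership test for $\mathcal C$, and the guarantee does not need one.

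\section{Conclusions}\label{sec:conclusions}

In Gaussian noise, an efficient test with false-alarm probability $e^{-k}$ yields an efficient estimator that recovers almost $2k$ of the signal energy, from essentially the same data. This identifies the computational thresholds of reliable detection and weak recovery, and it shows that change-point methods built on denoising give up at most a constant factor.

Three questions remain open. The degree of the polynomial in Theorem~\ref{thm:main} grows as $\epsilon\to0$, and we do not know whether this is necessary. We also do not know whether the logarithm in Theorem~\ref{thm:convex} can be removed. Finally, our construction rotates pairs of Gaussian samples, so an analogue for sparse random graphs would require another idea.

\appendix
\section{Appendix}

Section~\ref{app:steer} analyzes steering. Section~\ref{app:three} completes the proofs for Section~\ref{sec:main}. Sections~\ref{app:cp} and~\ref{app:convex} contain the proofs for Section~\ref{sec:tradeoffs}.

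\subsection{Analysis of the steering subroutine}\label{app:steer}

\begin{proof}[Proof of Proposition \ref{prop:steer}]
We have $B'-B=(b/N)\sum_in_i$, so $\|B'-B\|\le b$. Moreover
\begin{equation}\label{eq:sums}
\frac1N\sum_{i=1}^N\frac1{\sqrt{t_i}}\le2,\qquad\frac1N\sum_{i=1}^N\frac1{t_i}\le1+\log N\le2\sqrt N ,
\end{equation}
and the first bound gives $\|V\|\le1$.

Let $f(v)=\prob\{F(v)=1\}$ and $\psi_t(v)=\E f(v+\sqrt t\,g)$. For $t>0$ and any unit vector $a$,
\[
\nabla\psi_t(v)=\frac{\E[f(v+\sqrt t\,g)\,g]}{\sqrt t},\qquad\partial_a^2\psi_t(v)=\frac{\E[f(v+\sqrt t\,g)(\ip ag^2-1)]}t .
\]
Since $0\le f\le1$, these formulas give $\|\nabla\psi_t\|\le1/\sqrt{2\pi t}$ and $|\partial_a^2\psi_t|\le1/t$.

Put $D_i=\nabla\psi_{t_i}(Z_{i-1})$. Given $Z_{i-1}$, the Monte Carlo average has mean $D_i$ and mean squared error at most $p/(Mt_i)$. Projecting onto a ball that contains $D_i$ does not increase the error. Hence $\E\|\hat D_i-D_i\|\le\sqrt{p/(Mt_i)}$.

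The increment $B_i\sim\cN(\mu/N,I/N)$ is independent of $(Z_{i-1},\hat D_i)$, and $\|\mu+bn_i\|\le R$. With $t_{N+1}=0$, Taylor's formula therefore gives
\begin{align*}
\E[\psi_{t_{i+1}}(Z_i)\mid Z_{i-1},\hat D_i]&=\psi_{t_i}\Bigl(Z_{i-1}+\frac{\mu+bn_i}N\Bigr)\\
&\ge\psi_{t_i}(Z_{i-1})+\frac{\ip{D_i}{\mu+bn_i}}N-\frac{R^2}{2N^2t_i}\\
&\ge\psi_{t_i}(Z_{i-1})+\frac{\ip{\hat D_i}\mu+b\|\hat D_i\|-R\|\hat D_i-D_i\|}N-\frac{R^2}{2N^2t_i}.
\end{align*}
Take expectations and sum over $i$. Using \eqref{eq:sums} and $N^{-1}\sum_i\|\hat D_i\|\ge\|V\|$, we get
\[
\E f(B')\ge\E f(g)-\E\bigl[\ip V\mu-b\|V\|\bigr]-2R\sqrt{p/M}-R^2/\sqrt N .
\]
Each of the last two terms is at most $\xi/2$ in absolute value.
\end{proof}

\subsection{Proofs of results from Section \ref{sec:main}}\label{app:three}

\begin{proof}[Proof of Lemma \ref{lem:schedule}]
Start from $\tilde c_{m-1}=\sqrt\epsilon/2$ and define, for decreasing $j$,
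\[
c_j=\tilde c_j+h\tilde s_j/\tilde c_j,\qquad\tilde c_{j-1}^{\,2}=c_j^2-(1-\rho^2)\tilde s_{j-1}^{\,2}.
\]
The second relation with $j=m$ defines $c_m$. For $1\le j<m$ we have $\tilde s_{j-1}\le\tilde s_j\le1/\rho$, so
\[
(1-\rho^2)\tilde s_{j-1}^{\,2}\le2(1-\rho)\tilde s_j/\rho\le2h\tilde s_j\le c_j^2-\tilde c_j^{\,2}.
\]
Thus the recursion is well defined, and $\tilde c_j\ge\sqrt\epsilon/2$ for all $j$.

The first relation gives $e_j-\tilde e_j=h(-1,\tilde s_j/\tilde c_j)$, which is nonzero and orthogonal to $\tilde e_j$. The second, together with $s_j=\rho\tilde s_{j-1}$, gives $\|e_j\|=\|\tilde e_{j-1}\|$. By Pythagoras' theorem,
\[
\|e_j\|^2\le\|e_0\|^2=\|\tilde e_{m-1}\|^2+\sum_{i<m}r_i^2\le\frac1{\rho^2}+\frac\epsilon4+mh^2\Bigl(1+\frac4{\epsilon\rho^2}\Bigr).
\]
As $m\to\infty$ with $\epsilon$ fixed, $\rho\to1$ and $h=O(1/m)$. So the right side is at most $1+\epsilon/2$ for large $m$. Since $\|\tilde e_{m-1}\|\ge1$, we then also have $r_j\le1$.
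\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:drift}]
Put $\tau_j=\tau\rho^{j-m}$ and $a_j=1+\tau_j/(1+\rho)$. Let $f_m=f$, and define
\[
f_{j-1}=\exp\Bigl\{\frac{(1-\rho)K^2}{2\tau_j}\Bigr\}\,\bigl(T_\rho f_j^{a_j}\bigr)^{1/a_j}.
\]
For $H\ge0$, $v\in\R^p$ and $a>1$, a change of measure and H\"older's inequality give
\[
\E H(g+v)=\E\bigl[H(g)e^{\ip vg-\|v\|^2/2}\bigr]\le\|H\|_a\,e^{\|v\|^2/(2(a-1))}.
\]
Apply this with $H(\cdot)=f_j(\rho y_{j-1}+\sqrt{1-\rho^2}\,\cdot)$, $a=a_j$ and $v=(1-\rho)k_j/\sqrt{1-\rho^2}$. Since $\|v\|^2\le K^2(1-\rho)/(1+\rho)$, we obtain $\E[f_j(y_j)\mid y_{j-1},k_j]\le f_{j-1}(y_{j-1})$. Hence $\E f(y_m)\le\|f_0\|_1\le\|f_0\|_{1+\tau_0}$.

Next apply \eqref{eq:nelson} to $f_j^{a_j}$ with the exponent $(1+\tau_{j-1})/a_j\ge1$. Because
\[
(1-\rho^2)a_j+\rho^2(1+\tau_{j-1})=1+(1-\rho)\tau_j+\rho\tau_j=1+\tau_j,
\]
this gives $\|f_{j-1}\|_{1+\tau_{j-1}}\le\exp\{(1-\rho)K^2/(2\tau_j)\}\,\|f_j\|_{1+\tau_j}$. Finally, $\sum_{j=1}^m(1-\rho)/\tau_j\le1/\tau$, and $\|f\|_{1+\tau}\le(\E f(g))^{1/(1+\tau)}$ since $0\le f\le1$.
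\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:select}]
Write $X=\ip{v_1}\mu-\kappa$. We have $c\le\sum_l\prob\{X\ge l\}$, where $l$ runs over the integers in $[0,\Lambda]$. So some such $l$ satisfies $\prob\{X\ge l\}\ge c':=c/(2(l+1)^2)$. Call a candidate \emph{good} if $\ip{v_i}\mu\ge\kappa+l$.

Let $f(v)$ be the probability that Step 4 yields a good candidate from the input $\E U_1+v$. Then $\E f(g)\ge c'$, and so $\|f\|_{1-\varrho}\ge c'^D$. Given $U_0$, the candidates are independent, and each is good with probability $T_\varrho f(U_0-\E U_0)$. Put $\theta=(c'\zeta/4)^D$, and let $\gamma$ be the Gaussian measure of the set $\{T_\varrho f<\theta\}$. Inequality \eqref{eq:borell}, with $f'$ the indicator of this set, gives $\theta\ge c'^D\gamma^D$. Thus $\gamma\le\zeta/4$. Let
\[
I_l=\bigl\lceil(8(l+1)^2/(c\zeta))^{D+1}\bigr\rceil,\qquad\text{so that}\qquad\theta^{-1}\log(4/\zeta)\le I_l\le I .
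\]
With probability at least $1-\zeta/2$, some candidate $v_i$ with $i\le I_l$ is good.

Write $Y_{\rm val}=(\sqrt\epsilon/2)\mu+g$, where $g$ is independent of the candidates, and put $b_k=\sqrt{2\log(8k^2/\zeta)}$. With probability at least $1-\sum_k\zeta/(4k^2)\ge1-\zeta/2$, we have $|\ip{v_k}g|\le b_k$ for all $k$. On both events, comparing the score of $u$ with that of the good candidate gives
\[
\ip u\mu\ge\kappa+l-4b_{I_l}/\sqrt\epsilon .
\]
Now $b_{I_l}\le C\sqrt D\,\bigl(\sqrt{\log(2/(c\zeta))}+\sqrt l\bigr)$. The claim follows from $l-a\sqrt l\ge-a^2/4$.
\end{proof}

\begin{proof}[Optimality of the signal-to-noise ratio]
Fix $r\in(0,1)$ and $a\in(1,1/r)$. Let $\mu$ be $\sqrt{2a\log p}$ times the $i$th coordinate vector. The test that fires when $\max_ly_l\ge\sqrt{2a\log p}$ has level at most $p^{1-a}$ and power at least $1/2$. Now let $i$ be uniform and observe $Y=\sqrt r\mu+g$. Since $ar<1$, the number of coordinates of $Y$ that exceed $Y_i$ tends to infinity in probability. The posterior weight $\pi_l$ of an index is increasing in $Y_l$, so $\E\pi_i\to0$. Every estimator $u$ of norm one therefore satisfies
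\[
\E|u_i|\le\E\|\pi\|\le(\E\|\pi\|^2)^{1/2}=(\E\pi_i)^{1/2}\to0 .
\]
Thus $\ip u\mu=o(\sqrt{\log p})$ in probability, while $\log(1/\alpha)=(a-1)\log p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:threshold}]
Suppose that a polynomial-time test attains the exponent $a>0$ at $s$. With prior probability tending to one, its power at $\sqrt s\mu$ is at least $1/2$. Apply Theorem~\ref{thm:main} with $\alpha=e^{-aN_p}$, $\beta=1/2$ and $\zeta=1/N_p$. This gives $\mathcal Q((1+\epsilon)s)\ge2a(1-\epsilon)^2/s$. Letting $\epsilon\to0$ proves the upper bound.

For the lower bound, fix $0<t_1<\dots<t_{k+1}=s$ and values $a_i\ge0$ attainable in the definition of $\mathcal Q(t_i)$. By splitting $Y$, generate the values at these times of the process $Z_t=t\mu+(\text{standard Brownian motion})$. Compute $u_i$ from $Z_{t_i}/\sqrt{t_i}$, and put
\[
H=\sum_{i=1}^k\sqrt{a_i}\,\ip{u_i}{Z_{t_{i+1}}-Z_{t_i}},\qquad a=\sum_{i=1}^ka_i(t_{i+1}-t_i).
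\]
We may assume that $a>0$. By successive conditioning, the Brownian part of $H$ is sub-Gaussian with variance proxy $a$. The signal part is at least $a\sqrt{N_p}$ with probability tending to one. So the test $H\ge(1-\epsilon)a\sqrt{N_p}$ has power tending to one and level at most $e^{-(1-\epsilon)^2aN_p/2}$. Since $\mathcal Q$ is monotone, $a$ can be made arbitrarily close to $\int_0^s\mathcal Q$.
\end{proof}

\subsection{Proofs of the change-point results}\label{app:cp}

\begin{proof}[Proof of Lemma \ref{lem:direction}]
Let $k=\log(1/\alpha)$ and let $J$ be an even integer. Run the test on $J$ independent pairs of windows, and fire if at least $J/2$ runs fire. This is a test of length $Jw$ with power at least $1/2$ and level at most $2^J\alpha^{J/2}\le\alpha^{J/4}$. By Section~\ref{sec:split}, each of its two windows can be generated from a single sample of amplitude $a=\sqrt{Jw}/\sigma$. Call the resulting test on pairs of samples $\phi'$, and define
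\[
\phi(y,(W_1,W_2))=\phi'\bigl(W_1,(W_2+y)/\sqrt2\bigr),\qquad\nu=(ax,\sqrt2ax),\qquad\mu=\sqrt2a(x'-x).
\]
The hypotheses of Theorem~\ref{thm:main} hold with level $\alpha^{J/4}$ and $\beta=1/2$. Take $\epsilon=1/2$. The required input can be formed from $11Jw$ observations of each signal: $\tfrac32Jw+3Jw$ observations of $x$ supply $\nu$, and the difference of two averages of $6Jw$ observations supplies $\mu$. Since $\log(4/\zeta)\le4k$, with probability at least $1-\zeta$ we have
\[
\ip u\mu\ge\tfrac12\sqrt{Jk/2}-2C_{1/2}\sqrt k\ge\tfrac14\sqrt{Jk/2},
\]
once $J$ is a large enough universal constant. Dividing by $\sqrt2a$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cp}]
For $t\in J_i$, the observations that enter $S[t]$ directly lie in $J_{i-1}\cup J_i\cup J_{i+1}$, so they are independent of $u_i$. The noise in $S[t]$ is therefore $\cN(0,2\sigma^2/\ell)$. Its absolute value is less than $G/2$ except with probability $2e^{-G^2\ell/(16\sigma^2)}\le2n^{-4}$.

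If $t\in\tau^\star\cap J_i$, the condition $T_{\min}\ge4L$ places $J_{i-2}$ and $J_{i+2}$ inside the two segments adjacent to $t$. By Lemma~\ref{lem:direction}, the signal part of $S[t]$ is then at least $G$, except with probability $n^{-3}$. The total failure probability is at most $2n^{-3}+n^{-2}\le1/n$.

Outside the failure event, $S[t]\ge G/2$ at every change-point. Also $S[t]<G/2$ whenever $t$ is at distance at least $\ell$ from $\tau^\star$, because the signal part then vanishes. Two crossings near the same change differ by less than $2\ell$. Two crossings near different changes differ by more than $4L-2\ell\ge2\ell$. So each change produces exactly one report, with error at most $\ell-1\le4096\,w\log n/\log(1/\alpha)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:converse}]
Let $W$ consist of $T$ observations of $x$ and $2T-\ell$ observations of $x'$, all divided by $\sigma$, together with a sample $W_2$ of $x$ of amplitude $\sqrt{2\ell}/\sigma$. Define $\phi(y,W)$ as follows. Split $(W_2+y)/\sqrt2$ into $\ell$ observations, insert them between the two groups, restore the scale $\sigma$, and run the estimator. Fire if the estimate is below $T+\ell/2$.

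If $y$ has mean zero, the change is at $T+\ell$. If $y$ has mean $\mu=\sqrt{2\ell}(x'-x)/\sigma$, it is at $T$. So $\phi$ has level $\alpha_0$ and power at least $1/2$. For a small enough universal $\alpha_0$, Theorem~\ref{thm:main} with $\epsilon=1/2$ and $\zeta=1/4$ gives $\ip u{x'-x}\ge\sigma/\sqrt\ell$ with probability at least $3/4$. It uses $O(T)$ observations from each window.

Now take $16T$ further observations from each window. Fire if the difference of their averages has inner product at least $\sigma/(2\sqrt\ell)$ with $u$. This threshold equals $\sqrt{2T/\ell}$ standard deviations. Whatever $u$ is, the level is at most $e^{-T/\ell}$. The power is at least $\frac34\prob\{\cN(0,1)\le\sqrt2\}>\frac12$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qcd}]
Let $w=\lceil2d\rceil\le3d$. If $A<16w$, use blocks of length $16w$ and the threshold $-\infty$. Otherwise put $\alpha=w/A\le1/16$.

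As in \cite{Lai}, there is a reachable state from which a false alarm within $w$ steps has probability at most $\alpha$. Indeed, if this probability always exceeded $\alpha$, the run length would be less than $w\sum_{i\ge0}(1-\alpha)^i=A$. From this state, by Markov's inequality, the detector stops within $w$ steps with probability at least $1/2$ for every $\delta\in\mathcal D$. Regarded as a two-window test that ignores its first window, it separates every pair $(0,\delta)$ at level $\alpha$.

Use blocks of length $L=\max\{C_1,128\}\,w$. Compute the unit vectors by Lemma~\ref{lem:direction} with $\zeta=1/4$, simulating the observations of mean zero, and use the threshold $G$. Without a change, each block raises an alarm with conditional probability at most $e^{-G^2L/(2\sigma^2)}\le\alpha$. So the run length is at least $L/\alpha\ge A$. After a change, disjoint pairs of consecutive blocks raise alarms independently, each with probability at least $3/8$. So the delay is at most $L+16L/3\le Cd$.
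\end{proof}

\subsection{Construction of the convex relaxation}\label{app:convex}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Let $k=\lceil\log_2(2p)\rceil$ and $\lambda_i=45\cdot4^it$ for $1\le i\le k$. A \emph{trial} for $x\in\mathbb B$ at scale $\lambda=\lambda_i$ draws $B=\lambda x+g$ and steers it against $F$ with budget $b=\lceil\lambda\|x\|\rceil$, radius $2\lambda+1$ and accuracy $1/20$. The trial \emph{succeeds} if
\[
F(B')=1,\qquad\ip x{B'}\ge t+1,\qquad\|g\|\le5\sqrt p .
\]
A success yields the inequality $\ip\cdot{B'}\le t$, which holds on $\mathcal A$ and fails at $x$. Let $\mathcal V$ be the set of $x\in\mathbb B$ for which the success probability is at most $1/20$ at every scale, and put $\mathcal C=\operatorname{conv}(\mathcal V)$. Trials never succeed on $\mathcal A$, so $\mathcal A\subseteq\mathcal C$.

\emph{Points of $\mathcal V$ can be estimated.} Let $x\in\mathcal V$. Since $b\ge\|\lambda x\|$, Proposition~\ref{prop:steer} gives $\prob\{F(B')=1\}\ge9/20$. Exclude the events that the trial succeeds, that $\|g\|>5\sqrt p$, and that $\ip xg<-2$. Their probabilities are at most $1/20$, $1/25$ and $1/40$. Hence, with probability at least $1/4$, both $\ip x{B'}<t+1$ and $\ip xg\ge-2$. In that case $\tilde x=(B-B')/\lambda$ satisfies
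\[
\ip x{\tilde x}\ge\|x\|^2-\frac{t+3}\lambda,\qquad\|\tilde x\|^2\le\Bigl(\|x\|+\frac1\lambda\Bigr)^2\le\|x\|^2+\frac3\lambda .
\]
It follows that $\|\tilde x-x\|^2\le11t/\lambda<4^{-i-1}$.

\emph{The width is small.} Consider points of $\mathcal V$ at mutual distance at least $2^{-i}$ in a ball of radius $2^{1-i}$ around some $x_0$. Put $D=2^{1-i}\lambda_i=90\cdot2^it$. The budgets of these points take at most $2D+2$ values. For a fixed budget, $B\mapsto\tilde x$ is a fixed randomized map, and the events $\{\|\tilde x-x\|<2^{-i-1}\}$ are disjoint for distinct points $x$. Each has probability at least $1/4$ when $B\sim\cN(\lambda_ix,I)$. By the Cauchy--Schwarz inequality, each has probability at least $e^{-D^2}/16$ when $B\sim\cN(\lambda_ix_0,I)$. So there are at most $16(2D+2)e^{D^2}$ points.

Start from the unit ball and refine by maximal separated sets. By induction, $\mathcal V$ has a $2^{-i}$-net of size at most $\exp(C4^it^2)$ for each $i\le k$. Chaining along these nets gives
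\[
\omega(\mathcal C)=\omega(\mathcal V)\le C\sum_{i=1}^k2^{-i}\sqrt{4^it^2}+2^{-k}\sqrt p\le Ct\log(2p).
\]

\emph{The algorithm.} Start with $\mathcal P=\R^p$. Let $x$ be the projection of $y$ onto $\mathcal P\cap\mathbb B$, and run $r$ trials for $x$ at every scale. If none succeeds, stop with $\hat x=x$. Otherwise add the resulting inequality to $\mathcal P$ and repeat.

On a success, $\|B'\|\le H:=2\lambda_k+1+5\sqrt p$. So the next projection $x^+$ satisfies $\|x^+-x\|\ge1/H$. As $x^+$ was feasible in the previous round, $\|y-x^+\|^2\ge\|y-x\|^2+H^{-2}$. The function $\|y-\cdot\|^2$ varies by at most $4(\|y\|+1)$ on $\mathbb B$. Hence there are at most $H'=4(\|y\|+1)H^2+1$ rounds. In any one round, the probability of stopping at a point outside $\mathcal V$ is at most $(19/20)^r$. The choice $r=\lceil20\log(H'/\zeta)\rceil$ therefore gives $\hat x\in\mathcal V$ with probability at least $1-\zeta$.

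Finally, $x^\star\in\mathcal P\cap\mathbb B$, so the optimality of the projection gives $\ip{y-\hat x}{x^\star-\hat x}\le0$. This is the same as $\|\hat x-x^\star\|^2\le\ip\varepsilon{\hat x-x^\star}$, which proves \eqref{eq:basic}.
\end{proof}

\end{document}
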